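\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Hatano--Nelson model]{Hatano--Nelson model, Principal minors and Potential theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a non-Hermitian hopping operator of finite range on $\Z^d$ be perturbed by a bounded i.i.d. potential whose law satisfies a weak continuity condition. Combining logarithmic potentials with a lower bound for determinants with a random diagonal, we show in every dimension that the empirical spectral distribution in finite volume converges with probability one. For periodic boundary conditions, which include the Hatano--Nelson model, the limit is the Brown measure of the infinite operator. For open boundary conditions the limit does not depend on the shape of the sample, and its potential is a minimum over imaginary gauge fields. For vanishing disorder we obtain the amoeba formula of Wang, Song and Wang.
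\end{abstract}

\maketitle

\section{Introduction}

Let $\{V_x\}$, $x\in\Z^d$, be independent and identically distributed (i.i.d.) real or complex random variables such that, for some $K<\infty$,
\begin{equation}\label{V}
|V_0|\le K,\qquad \sup_{w\in\C}E\Big(\log^+\frac1{|V_0-w|}\Big)^4<\infty .
\end{equation}
Every compactly supported law with a bounded density on $\R$ or on $\C$ satisfies (\ref{V}). Let $S\subset\Z^d\setminus\{0\}$ be a finite set which generates $\Z^d$ as a semigroup, and let $a_v$, $v\in S$, be nonzero complex numbers. On $\ell^2(\Z^d)$ put
$$
H=A+V,\qquad (A\psi)(x)=\sum_{v\in S}a_v\psi(x+v),\qquad (V\psi)(x)=V_x\psi(x).
$$
For $g\in\R^d$, let $H_g$ be the operator obtained by replacing $a_v$ with $a_ve^{g\cdot v}$. The vector $g$ is called an imaginary gauge field.

There are two usual ways to pass to a matrix. {\it Open} boundary conditions give the restriction $H_\Lambda$ of $H$ to a finite set $\Lambda\subset\Z^d$. {\it Periodic} boundary conditions give the matrix $H_L^{\per}$ on $\Lambda=\{1,\dots,L\}^d$, where $x+v$ is read modulo $L$. The empirical spectral distribution of an $N\times N$ matrix $M$ with eigenvalues $z_1,\dots,z_N$ is
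$$
\mu_M=\frac1N\sum_{k=1}^N\delta_{z_k}.
$$
The problem is to decide whether $\mu_{H_L^{\per}}$ and $\mu_{H_\Lambda}$ converge as the volume grows, and to find the limits.

The best known case is the Anderson model in an imaginary gauge field on the torus. Hatano and Nelson \cite{HN} introduced it in 1996 to describe the depinning of flux lines in superconductors, where the physical dimension is $d=2$. They predicted that the spectrum leaves the real axis at a critical value of the field. For $d=1$ the limiting distribution was found by Goldsheid and Khoruzhenko \cite{GK1,GK2}, who later treated general non-Hermitian Jacobi matrices \cite{GK3}. For $d\ge2$ there are determinant identities and numerical studies, for example \cite{Mol}, but to our knowledge even the existence of a limit has remained open.

For open boundary conditions, $d=1$ and $V=0$, the answer is due to Schmidt and Spitzer \cite{SS} and Hirschman \cite{Hir}. Small tridiagonal random perturbations of tridiagonal matrices are studied in \cite{GS}. In higher dimensions Wang, Song and Wang \cite{WSW} proposed, on heuristic and numerical grounds, that for a generic shape or in the presence of weak local disorder the limit is given by the {\it amoeba formula}
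\begin{equation}\label{amoeba}
\frac1{2\pi}\Delta_z\min_{g\in\R^d}\mathcal R(z,g).
\end{equation}
Here $\Delta_z$ is the distributional Laplacian and $\mathcal R$ is the Ronkin function
$$
\mathcal R(z,g)=\int_{[0,2\pi]^d}\log\Big|\sum_{v\in S}a_ve^{v\cdot(g+i\theta)}-z\Big|\frac{d\theta}{(2\pi)^d}.
$$

Four groups of methods bear on the problem.

1. {\it Transfer matrices.} The one-dimensional results rest on products of matrices of fixed size. For $d\ge2$ the transfer matrices have size of order $L^{d-1}$ and there are only $L$ of them, so the limit theorems for such products do not apply.

2. {\it Regularization by noise.} \'Sniady \cite{Sn} showed that a small Gaussian perturbation of all the entries forces convergence to the Brown measure. See \cite{BPZ,SV} for Toeplitz matrices. Such noise couples distant sites and erases the boundary condition, which a random potential need not do.

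3. {\it Sparse and band matrices.} Limit laws are now known for sparse i.i.d. matrices \cite{SSS} and random regular digraphs \cite{HH}, where the graph is itself random. They are also known for band matrices and variance profiles \cite{Han,HS}, where the number of random entries in a row tends to infinity. Our graph is fixed and each row has one random entry.

4. {\it Potential theory.} Pan and Zhou \cite{PZ} proved the circular law by showing that $N^{-1}\log|\det(M-z)|$ converges for each $z$ and applying the Lower Envelope Theorem. They controlled the singularity of the logarithm by small ball estimates which are not affected by a deterministic shift. We follow this scheme, with one necessary change. The open and periodic matrices on a cube differ by a matrix of rank $O(L^{d-1})$, so their shifts have the same limiting singular value distribution. Their eigenvalues can nevertheless have different limits. Hence the contribution of the small singular values is not always negligible, and it has to be computed.

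To state the results, define
\begin{equation}\label{f}
\begin{split}
f_\eta(z,g)&=\tfrac12E\big\langle\delta_0,\log\big(\eta^2+(H_g-z)^*(H_g-z)\big)\delta_0\big\rangle,\\
f(z,g)&=\inf_{\eta>0}f_\eta(z,g).
\end{split}
\end{equation}
Thus $f(z,g)$ is the logarithm of the Fuglede--Kadison determinant of $H_g-z$, and $(2\pi)^{-1}\Delta_zf(z,g)$ is by definition the Brown measure of $H_g$ \cite{Br}. If $V=0$, the Fourier transform gives $f=\mathcal R$. Lemma \ref{lemf} shows that $f(z,\cdot)$ is finite and convex and attains its minimum.

\begin{theorem}\label{main}
Let $d\ge1$ and assume (\ref{V}).

(a) With probability one, $\mu_{H_L^{\per}}$ converges weakly, as $L\to\infty$, to the Brown measure $(2\pi)^{-1}\Delta_zf(z,0)$ of $H$.

(b) Let $\Lambda_n\subset\Z^d$ be finite sets with $|\Lambda_n|\ge n$ and $|\partial\Lambda_n|/|\Lambda_n|\to0$, where $\partial\Lambda_n$ is the set of sites of $\Lambda_n$ with a neighbour outside $\Lambda_n$. With probability one, $\mu_{H_{\Lambda_n}}$ converges weakly to the probability measure
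$$
\frac1{2\pi}\Delta_z\min_{g\in\R^d}f(z,g).
$$
\end{theorem}

\begin{remark}
There is no assumption of localization and no restriction on the strength of the disorder. If $a_v=a_{-v}$ for all $v$, transposition shows that $f(z,\cdot)$ is even, and the two limits coincide. Laws with atoms, such as Bernoulli potentials, are not covered.
\end{remark}

For the Hatano--Nelson model we obtain the transition in every dimension.

\begin{corollary}\label{cor}
Let $S$ consist of the $2d$ unit vectors, let $a_v=1$, and let $V_0$ be real and satisfy (\ref{V}). Denote by $\mu_g$ the almost sure limit of the spectral distribution of $(H_g)_L^{\per}$. There is a compact convex set $G=-G\subset\R^d$ such that $\mu_g$ is the density of states $\mu_0$ of the Anderson model for $g\in G$, while $\mu_g(\C\setminus\R)>0$ for $g\notin G$. If $V_0$ has a density whose supremum is small enough, depending on $d$, then $G$ contains a neighbourhood of the origin.
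\end{corollary}

The amoeba formula appears when the disorder tends to zero with the size of the sample.

\begin{theorem}\label{weak}
Assume (\ref{V}). Let $\mathcal D\subset\R^d$ be a bounded domain with Lipschitz boundary and $\Lambda_L=L\mathcal D\cap\Z^d$. Suppose that $\lambda_L>0$, $\lambda_L\to0$ and $\log(1/\lambda_L)=o(L^{1/3})$. Then, with probability one, the empirical spectral distribution of $(A+\lambda_LV)_{\Lambda_L}$ converges weakly to (\ref{amoeba}).
\end{theorem}

\begin{remark}
One may take for $\lambda_L$ any negative power of $L$. We do not claim that the exponent $1/3$ is optimal, and we make no assertion for $\lambda_L=0$.
\end{remark}

The place of the smallest singular value bound of \cite{PZ} is taken by the next theorem. For an $N\times N$ matrix $M$ and $p\in\R^N$, set
$$
M_p(x,y)=e^{p(y)-p(x)}M(x,y),\qquad
\LL_\eta(M,p)=\tfrac12\log\det(\eta^2+M_p^*M_p).
$$
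Since $M_p$ is similar to $M$, we have $\log|\det M|\le\LL_\eta(M,p)$ for every $p$. When the diagonal is random, the best of these upper bounds is nearly attained.

\begin{theorem}\label{small}
Let $V_1,\dots,V_N$ be i.i.d. and satisfy (\ref{V}). Let $M=B+\diag(V_1,\dots,V_N)$, where $B$ is any fixed complex matrix. Then for $0<\eta\le1/2$,
\begin{equation}\label{small1}
0\le E\inf_{p\in\R^N}\LL_\eta(M,p)-E\log|\det M|\le\frac{CN}{|\log\eta|^{3}},
\end{equation}
and
\begin{equation}\label{small2}
E\big|\log|\det M|-E\log|\det M|\big|^4\le CN^2,
\end{equation}
where $C$ depends only on the law of $V_1$.
\end{theorem}

\begin{remark}
Several of our tools adapt known ideas. The induction in Lemma \ref{lemstable} is a variant of Gurvits's capacity method \cite{Gur}, in the two-polynomial form developed by Anari and Oveis Gharan \cite{AO} and by Straszak and Vishnoi \cite{StV}. Lemma \ref{lemf}(iii) is a Szeg\H o formula of the kind proved by Helson and Lowdenslager \cite{HL}; see also \cite{LT}. The reduction to affine functions in Lemma \ref{lemaff} is modelled on the blow-up method of Fonseca and M\"uller \cite{FM}.
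\end{remark}

Section 2 proves Theorem \ref{small}. Section 3 evaluates the infimum over $p$ on the lattice and deduces the other results. The letter $C$ stands for finite constants which may change from line to line.

\section{Small determinants}

For $T\subset\{1,\dots,N\}$ let $D_T(M)$ be the determinant of $M$ with the rows and columns in $T$ deleted. An empty determinant equals $1$. We compare both terms of (\ref{small1}) with
$$
Z_t(M)=\sum_Tt^{2|T|}|D_T(M)|^2,\qquad t>0 .
$$

\subsection{A small ball estimate}

Put
$$
\omega(t)=\sup_{w\in\C}\tfrac12E\log\Big(1+\frac{t^2}{|V_1-w|^2}\Big).
$$
Let $0<t\le3/4$ and $Y=\log^+(1/|V_1-w|)$. The variable $\frac12\log(1+t^2|V_1-w|^{-2})$ is at most $t/2$ when $Y\le\frac12|\log t|$, and it is always at most $1+Y$. Hence (\ref{V}) gives
\begin{equation}\label{omega}
\omega(t)\le C|\log t|^{-3}.
\end{equation}

\begin{lemma}\label{lemball}
For $M$ as in Theorem \ref{small}, $\log|\det M|$ is integrable and
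$$
\tfrac12E\log Z_t(M)\le E\log|\det M|+N\omega(t).
$$
\end{lemma}

\begin{proof}
Let $Z^{(j)}$ be the part of the sum $Z_t(M)$ with $T\subset\{1,\dots,j\}$, so that $Z^{(0)}=|\det M|^2$ and $Z^{(N)}=Z_t(M)$. If $j\notin T$, then $D_T$ is affine in $V_j$ with slope $D_{T\cup\{j\}}$. Therefore the vector $(t^{|T|}D_T)_{T\subset\{1,\dots,j-1\}}$ has the form $\alpha+V_j\beta$, where $\alpha,\beta$ do not involve $V_j$, and
$$
Z^{(j-1)}=\|\alpha+V_j\beta\|_2^2,\qquad Z^{(j)}=Z^{(j-1)}+t^2\|\beta\|_2^2.
$$
Orthogonal projection on $\beta$ gives $\|\alpha+V_j\beta\|_2\ge|V_j-w_j|\,\|\beta\|_2$, with $w_j$ independent of $V_j$ (take $w_j=0$ if $\beta=0$). Thus, almost surely,
$$
t^{2N}\le Z_t(M)\le|\det M|^2\prod_{j=1}^N\Big(1+\frac{t^2}{|V_j-w_j|^2}\Big).
$$
Take logarithms and expectations, noting that $|\det M|$ is bounded.
\end{proof}

\subsection{Principal minors and diagonal similarity}

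The next inequality is deterministic. What matters is that the loss per row tends to zero with $\eta/t$.

\begin{lemma}\label{lemstable}
For every complex $N\times N$ matrix $M$ and all $\eta,t>0$,
$$
\inf_{p\in\R^N}\det(\eta^2+M_p^*M_p)\le\Big(1+\frac{\eta^2}{t^2}\Big)^NZ_t(M).
$$
\end{lemma}

\begin{proof}
A polynomial is called stable if it is identically zero or has no zero with all variables in the open upper half-plane. Stability is preserved by multiplying a variable by a positive number, identifying two variables, differentiating, and giving a variable a real value \cite[Lemma 2.4]{Wag}.

For $|I|=|J|$ let $m_{I,J}$ be the squared modulus of the determinant of $M$ with the rows $I$ and the columns $J$ deleted. By the Cauchy--Binet formula,
$$
P_0(x,y):=\det\big(\diag(x)+M\diag(y)M^*\big)=\sum_{|I|=|J|}m_{I,J}\prod_{i\in I}x_i\prod_{j\notin J}y_j .
$$
This polynomial is stable, because the matrix has positive definite imaginary part when all $x_i,y_j$ lie in the upper half-plane. Define $P_1,\dots,P_N$ recursively by writing
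$$
P_{j-1}=\alpha y_j+\beta x_jy_j+\gamma+\delta x_j,\qquad P_j=\alpha+t^2\delta .
$$
Here $\alpha,\beta,\gamma,\delta$ are polynomials with nonnegative coefficients in the variables of index greater than $j$. The step retains the terms in which $j$ belongs to both or to neither of $I,J$. Hence $P_N=Z_t(M)$.

Suppose that $P_{j-1}$ is stable, and let $\rho>0$. Substituting $x_j=\rho s$ and $y_j=s$, we see that
\begin{equation}\label{quad}
\rho\beta s^2+(\alpha+\rho\delta)s+\gamma
\end{equation}
is stable. Its derivative at $s=0$, for $\rho=t^2$, is $P_j$. So all the $P_j$ are stable.

Now give positive values to the variables of index greater than $j$. Then (\ref{quad}) is a stable real polynomial in $s$, so $(\alpha+\rho\delta)^2\ge4\rho\beta\gamma$. As $\rho>0$ is arbitrary, $\beta\gamma\le\alpha\delta$. With $x_j=\eta s_j$ and $y_j=s_j/\eta$ we obtain
\begin{align*}
\inf_{s_j>0}\frac{P_{j-1}}{y_j}&=\alpha+2\eta\sqrt{\beta\gamma}+\eta^2\delta\\
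&\le(\sqrt\alpha+\eta\sqrt\delta)^2\le\Big(1+\frac{\eta^2}{t^2}\Big)P_j .
\end{align*}
Applying this for $j=1,\dots,N$ gives
$$
\inf_{s_1,\dots,s_N>0}\frac{P_0}{y_1\cdots y_N}\le\Big(1+\frac{\eta^2}{t^2}\Big)^NZ_t(M).
$$
Finally, put $s_j=e^{2p(j)}$ and $p(I)=\sum_{i\in I}p(i)$. The quotient on the left becomes
\begin{equation}\label{CB}
\sum_{|I|=|J|}\eta^{2|I|}m_{I,J}\,e^{2p(I)-2p(J)}=\det(\eta^2+M_p^*M_p),
\end{equation}
again by the Cauchy--Binet formula.
\end{proof}

\subsection{Proof of Theorem \ref{small}}

Lemmas \ref{lemball} and \ref{lemstable} with $t=\sqrt\eta$ bound the difference in (\ref{small1}) by $N(\eta/2+\omega(\sqrt\eta))$. Now use (\ref{omega}).

For (\ref{small2}), let $E_j$ denote integration in $V_j$ alone. Since $\det M$ is affine in $V_j$, the variable $\log|\det M|-E_j\log|\det M|$ is either zero or equal to $\log|V_j-w|-E_j\log|V_j-w|$, with $w$ independent of $V_j$. Its fourth moment is bounded uniformly in $w$: use (\ref{V}) if $|w|\le2K$, and note that its modulus is at most $\log3$ otherwise. By Jensen's inequality, the martingale differences obtained by revealing $V_1,\dots,V_N$ in turn have bounded fourth moments. Burkholder's inequality gives (\ref{small2}). \qed

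\section{The convergence of logarithmic potential and the limit laws}

Fix $z\in\C$ and abbreviate $f(g)=f(z,g)$ and $f_\eta(g)=f_\eta(z,g)$. Constants may depend on $d$, $A$, $K$ and $z$. Lemmas \ref{lemf}--\ref{lemlow} use only that the potential is bounded and i.i.d., so they also hold for $V=0$.

Distances between sites are taken in the maximum norm, and $\Omega^k$ is the set of sites within distance $k$ of $\Omega$. Let $r=\max_{v\in S}\|v\|_\infty$. We write $M$ for $H_{\Lambda_n}-z$ or $H_L^{\per}-z$ (with $L>2r$), $\Lambda$ for its index set, and $N=|\Lambda|$. The set $S$ lies in no closed half-space through the origin, so $0$ is an interior point of its convex hull. By a {\it vertex} we mean a vertex of this convex hull.

\subsection{Volumes and distances}

For $\Omega\subset\Lambda$ let $\vol_p(\Omega)$ be the square root of the Gram determinant of the columns of $M_p$ indexed by $\Omega$. We use the same notation for the infinite matrix $(H-z)_p$. The two meanings agree when $\Omega^r\subset\Lambda$. Columns whose indices are more than $2r$ apart have disjoint supports, so $\vol_p$ is multiplicative over sets separated in this way. From
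$$
\det(\eta^2+M_p^*M_p)=\sum_{\Omega\subset\Lambda}\eta^{2|\Lambda\setminus\Omega|}\vol_p(\Omega)^2
$$
we have, for every $\Omega\subset\Lambda$,
\begin{equation}\label{sel}
\LL_\eta(M,p)\ge\log\vol_p(\Omega)-|\Lambda\setminus\Omega|\log(1/\eta).
\end{equation}

Let $\prec$ be the lexicographic order on $\Z^d$, and put
$$
d_y(g)=\dist\big((H_g-z)\delta_y,\ \operatorname{span}\{(H_g-z)\delta_x:x\prec y\}\big).
$$

\begin{lemma}\label{lemf}
(i) In the open case, $N^{-1}E\LL_\eta(M,p)\to f_\eta(g)$ for $p(x)=g\cdot x$. In the periodic case, $N^{-1}E\LL_\eta(M,0)\to f_\eta(0)$.

(ii) The function $f$ is convex, and for every vertex $v$,
$$
\log|a_v|+g\cdot v\le f(g)\le C+\max_{u\in S}g\cdot u .
$$
In particular $f$ attains its minimum.

(iii) For each $g$, the field $\log d_y(g)$ is bounded, stationary and ergodic. Moreover $\log d_y(g)\le C(1+|g|)$ and $E\log d_0(g)=f(g)$.

(iv) If $\Omega\subset\Z^d$ is finite and $|p(x)-g\cdot x-c|\le h$ on $\Omega^r$, then for the infinite matrix
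$$
\log\vol_p(\Omega)\ge\sum_{y\in\Omega}\log d_y(g)-2h|\Omega^r\setminus\Omega| .
$$
\end{lemma}

\begin{proof}
(i) For fixed $g$ the matrices involved have bounded norms, so $\log(\eta^2+\cdot)$ may be approximated uniformly by a polynomial. For a polynomial, the diagonal entries agree with those of the infinite operator except at the $o(N)$ sites within a fixed distance of the boundary. This proves (i). The same argument shows that, along growing cubes $Q$,
\begin{equation}\label{gram}
\frac1{2|Q|}E\log\det\big(\eta^2+(H_g-z)^*(H_g-z)\big)_Q\longrightarrow f_\eta(g).
\end{equation}

(ii) By (\ref{CB}), $\LL_\eta(M,p)$ is convex in $p$. So $f_\eta$ is convex by (i), and so is its decreasing limit $f$. The upper bound follows from $\|H_g-z\|\le C\exp(\max_{u\in S}g\cdot u)$.

For a vertex $v$ choose $\theta\in\R^d$ with $\theta\cdot u<\theta\cdot v$ for all $u\in S\cup\{0\}$ other than $v$. If $y'\ne y$, the entry of $H-z$ in position $(y-v,y')$ vanishes unless $\theta\cdot y'<\theta\cdot y$. Thus the submatrix with rows $\Omega-v$ and columns $\Omega$ is triangular, and
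\begin{equation}\label{tri}
\log\vol_p(\Omega)\ge\sum_{y\in\Omega}\big(\log|a_v|+p(y)-p(y-v)\big).
\end{equation}
Together with (\ref{gram}), this gives the lower bound.

(iii) The field is a translation covariant function of an i.i.d. field, so it is stationary and ergodic. Clearly $d_y(g)\le\|H_g-z\|$. Let $v$ be the lexicographically smallest element of $S$; then $v\prec0$. All columns with index $x\prec y$ vanish in the row $y-v$, so $d_y(g)\ge|a_v|e^{g\cdot v}$.

The matrix in (\ref{gram}) is the Gram matrix of the vectors $W_y=((H_g-z)\delta_y,\eta\delta_y)$, $y\in Q$. Its determinant is the product of the squared distances from $W_y$ to the span of its predecessors in $Q$. Each distance is at least $d_y(g)$. If $\{y\}^m\subset Q$, it is at most
$$
d_y^{\eta,m}=\dist\big(W_y,\operatorname{span}\{W_x:x\prec y,\ \|x-y\|_\infty\le m\}\big).
$$
Hence $E\log d_0(g)\le f_\eta(g)\le E\log d_0^{\eta,m}$. As $\eta\downarrow0$ and $m\uparrow\infty$, $d_0^{\eta,m}$ decreases to $d_0(g)$. The formula follows by bounded convergence.

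(iv) If $q(x):=p(x)-g\cdot x-c$ vanishes, write the volume as a product of distances as above. In general, $\vol_p(\Omega)^2$ is the sum of the squared moduli of the minors with columns $\Omega$ and rows $I\subset\Omega^r$, $|I|=|\Omega|$. The presence of $q$ multiplies such a minor by $\exp(\sum_\Omega q-\sum_Iq)$. The symmetric difference of $I$ and $\Omega$ has at most $2|\Omega^r\setminus\Omega|$ elements, which proves the claim.
\end{proof}

Write $\nabla_vp(y)=p(y)-p(y-v)$. For $Q\subset\Z^d$ let $\|\nabla p\|_Q$ be the sum of $|p(x)-p(y)|$ over the nearest neighbour edges in $Q$. Fix $r_1\ge r$ such that every unit vector can be reached from $0$ by a path in $[-r_1,r_1]^d$ with steps in $S$. Let $\Lambda^\circ$ be the set of $x\in\Z^d$ with $\{x\}^{r_1}\subset\Lambda$.

\begin{lemma}\label{lemgrad}
If $0<\eta\le1/2$ and $\LL_\eta(M,p)\le\LL_\eta(M,0)$, then
$$
\sum_{v\in S}\sum_y(\nabla_vp(y))^++\|\nabla p\|_{\Lambda^\circ}\le CN\log(1/\eta),
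$$
with $C$ independent of $\eta$. Here $y$ runs over $\Lambda\cap(\Lambda+v)$ in the open case and over the whole torus in the periodic case.
\end{lemma}

\begin{proof}
Split $\Lambda$ into $(4r+1)^d$ classes, each consisting of sites more than $2r$ apart (on the torus in the periodic case). Fix $v$ and a class, and let $\Omega$ be the set of its admissible sites $y$ with $\nabla_vp(y)>0$. These columns of $M_p$ are orthogonal, and their norms are at least $|a_v|e^{\nabla_vp(y)}$. Since $\LL_\eta(M,0)\le CN$, inequality (\ref{sel}) bounds the first sum.

If $x,y\in\Lambda^\circ$ are neighbours and $p(y)\ge p(x)$, then $p(y)-p(x)$ is at most the sum of the terms $(\nabla_vp)^+$ along a translate of one of the fixed paths. Each term is used a bounded number of times.
\end{proof}

\subsection{Approximation by affine functions}

To apply Lemma \ref{lemf}(iv) we need sets on which $p$ is close to an affine function. The error multiplied by the size of the boundary must be small compared with the volume.

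\begin{lemma}\label{lemaff}
Given $K_1,\delta>0$, there are a finite set $\Xi\subset\R^d$ and an integer $k_0$ with the following property. Let $\ell$ be a multiple of $k_0!$, let $Q=\{1,\dots,\ell\}^d$, and let $\|\nabla p\|_Q\le K_1\ell^d$. Then for some $k\le k_0$ there are distinct cubes $Q_i$ from the subdivision of $Q$ into $k^d$ equal cubes, sets $\Omega_i$, slopes $\xi_i\in\Xi$, and numbers $c_i\in\R$, $h_i\ge0$, such that
\begin{equation}\label{aff1}
\Omega_i^{3r}\subset Q_i,\qquad|p(x)-\xi_i\cdot x-c_i|\le h_i\quad\text{on }\Omega_i^{3r},
\end{equation}
and
\begin{equation}\label{aff2}
\Big|Q\setminus\bigcup_iQ_i\Big|+\sum_ib_i\le\delta\ell^d,
\end{equation}
where $b_i=(1+|\xi_i|)|Q_i\setminus\Omega_i|+h_i|\Omega_i^{3r}\setminus\Omega_i|$.
\end{lemma}

\begin{proof}
We use two facts about functions of bounded variation on $(0,1)^d$ \cite[Theorems 3.23, 3.44 and 3.83]{AFP}. First, a sequence with mean zero and total variation at most $K_1$ has a subsequence converging in $L^1$ to a function $u$ of total variation at most $K_1$. Second, the density $\nabla u$ of the absolutely continuous part of the gradient satisfies, for almost every $x$,
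\begin{equation}\label{CZ}
\int_{|y-x|<\rho}|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\,dy=o(\rho^{d+1}),\qquad\rho\to0.
\end{equation}

Suppose that the lemma is false. For each $m$ take $k_0=m$, let $\Xi_m$ consist of the first $m$ points in an enumeration of $\mathbb Q^d$, and choose a counterexample $(\ell_m,p_m)$ in which $p_m$ has mean zero. The step functions $u_m(x)=p_m(\lceil\ell_mx\rceil)/\ell_m$ have total variation at most $K_1$. Along a subsequence, $u_m\to u$ in $L^1$.

Put $K_2=4K_1/\delta$, so that $|\nabla u|<K_2$ outside a set of measure at most $\delta/4$. Let $\e\in(0,1)$ be small; it will depend only on $K_1,\delta,d,r$. By (\ref{CZ}) there is $k$ such that, on a proportion at least $1-\delta/2$ of the cubes of side $1/k$, the mean distance from $u$ to some affine function with rational slope of length less than $K_2$ is less than $\e/k$.

Take $m\ge k$ large, and write $\ell=\ell_m$, $p=p_m$, $s=\ell/k$. The corresponding lattice cubes $Q_i$ cover all but $\delta\ell^d/2$ sites, their slopes $\xi_i$ belong to $\Xi_m$, and for suitable $c_i$,
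$$
\sum_{x\in Q_i}q_i(x)\le\e s^{d+1},\qquad q_i(x):=|p(x)-\xi_i\cdot x-c_i|.
$$
Let $n_i(h)$ be the number of edges of $Q_i$ with exactly one endpoint in $\{q_i\le h\}$. Then
$$
\int_0^\infty n_i(h)\,dh=\|\nabla q_i\|_{Q_i}\le\|\nabla p\|_{Q_i}+dK_2s^d=:w_i .
$$
The integral of $dh/h$ over $[\e^{1/2}s,\e^{1/4}s]$ is $|\log\e|/4$. So this interval contains a point $h_i$ with $h_in_i(h_i)\le4w_i/|\log\e|$. For large $m$ we have $h_i\ge1$.

Let $U_i=\{x\in Q_i:q_i(x)\le h_i\}$ and $\Omega_i=\{x:\{x\}^{3r}\subset U_i\}$. Then (\ref{aff1}) holds, and Markov's inequality gives $|Q_i\setminus U_i|\le\e^{1/2}s^d$. Every site of $U_i\setminus\Omega_i$ is within distance $3r$ of the complement of $Q_i$ or of an edge counted by $n_i(h_i)$. Therefore
$$
|U_i\setminus\Omega_i|\le h_i|U_i\setminus\Omega_i|\le C\big(w_i/|\log\e|+\e^{1/4}s^d\big).
$$
Since $\Omega_i^{3r}\subset U_i$, summation gives
$$
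\sum_ib_i\le C(1+K_2)\Big(\e^{1/4}+\frac{K_1+dK_2}{|\log\e|}\Big)\ell^d .
$$
For small $\e$ this is at most $\delta\ell^d/2$. Then (\ref{aff2}) holds, contrary to the choice of $(\ell_m,p_m)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $F(z)=\min_gf(z,g)$ in the open case and $F(z)=f(z,0)$ in the periodic case.

\begin{lemma}\label{lemlow}
For every fixed $\eta\in(0,1/2]$,
$$
\liminf_{N\to\infty}\frac1NE\inf_p\LL_\eta(M,p)\ge F(z).
$$
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. In this proof constants may depend on $\eta$, but not on $\delta$, $\ell$, $N$ or $p$. It suffices to consider $p$ with $\LL_\eta(M,p)\le\LL_\eta(M,0)$. Then $\|\nabla p\|_{\Lambda^\circ}\le C_0N$ by Lemma \ref{lemgrad}. Take $\Xi$ and $k_0$ from Lemma \ref{lemaff} with $K_1=C_0/\delta$.

Tile $\Z^d$ by cubes of side $\ell$, a multiple of $k_0!$, and keep the tiles contained in $\Lambda^\circ$. For fixed $\ell$ they cover all but $o(N)$ sites of $\Lambda$. Define
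$$
\mathcal E=\sum_{\xi\in\Xi}\ \sum_{k\le k_0}\ \sum_{Q'}\Big|\sum_{y\in Q'}\big(\log d_y(\xi)-f(\xi)\big)\Big|,
$$
where $Q'$ runs over the cubes of side $\ell/k$ which subdivide these tiles. The variable $\mathcal E$ does not depend on $p$. By Lemma \ref{lemf}(iii) and the mean ergodic theorem, we can fix $\ell$ so large that $E\mathcal E\le\delta N$.

Given $p$, discard the tiles $Q$ with $\|\nabla p\|_Q>K_1\ell^d$. They cover at most $\delta N$ sites. Apply Lemma \ref{lemaff} to each remaining tile and collect all the pieces. For large $N$,
\begin{equation}\label{total}
\Big|\Lambda\setminus\bigcup_iQ_i\Big|+\sum_ib_i\le3\delta N .
\end{equation}
In particular $\Omega=\bigcup_i\Omega_i$ misses at most $3\delta N$ sites. The sets $\Omega_i$ are more than $2r$ apart. Parts (iii) and (iv) of Lemma \ref{lemf} therefore give
\begin{equation}\label{good}
\begin{split}
\log\vol_p(\Omega)&\ge\sum_i\Big(\sum_{y\in Q_i}\log d_y(\xi_i)-Cb_i\Big)\\
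&\ge\sum_i|Q_i|f(\xi_i)-\mathcal E-C\delta N .
\end{split}
\end{equation}

{\it Open case.} Since $f(\xi_i)\ge F(z)$, inequalities (\ref{sel}), (\ref{total}) and (\ref{good}) yield
\begin{equation}\label{goal}
\LL_\eta(M,p)\ge NF(z)-\mathcal E-C\delta N .
\end{equation}

{\it Periodic case.} The slopes $\xi_i$ need not average to zero, because $p$ may have large jumps outside the sets $\Omega_i$. We account for these jumps by selecting more columns.

Fix a vertex $v$. For $s\in\Z/L\Z$ let $\Sigma_s$ be the set of sites with some coordinate in $\{s+1,\dots,s+2r\}$ modulo $L$. By Lemma \ref{lemgrad} and averaging over $s$, there is $s$ with
$$
\sum_{y\in\Sigma_s}(\nabla_vp(y))^+\le CN/L .
$$
Let $\Omega'=\Lambda\setminus(\Sigma_s\cup\bigcup_i\Omega_i^{2r})$. This set has at most $3\delta N$ sites and is more than $2r$ away from $\Omega$.

The complement of $\Sigma_s$ can be identified with a cube in $\Z^d$ of side $L-2r$. For $y,y'$ in this cube and $u\in S\cup\{0\}$, the congruence $y'-y\equiv u-v$ modulo $L$ forces equality. So the submatrix with rows $\Omega'-v$ and columns $\Omega'$ is again triangular, and (\ref{tri}) holds for $\Omega'$. The sum of $\nabla_vp$ over the torus is zero. Hence, for large $L$,
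$$
\log\vol_p(\Omega')\ge-\sum_i\sum_{y\in\Omega_i^{2r}}\nabla_vp(y)-C\delta N .
$$
Both $\Omega_i^{2r}$ and $\Omega_i^{2r}-v$ contain $\Omega_i$ and are contained in $\Omega_i^{3r}$. By (\ref{aff1}), the inner sum differs from $|Q_i|\,\xi_i\cdot v$ by at most $Cb_i$. Applying (\ref{sel}) to $\Omega\cup\Omega'$ and using (\ref{good}), we obtain
\begin{equation}\label{tilt}
\LL_\eta(M,p)\ge\sum_i|Q_i|\big(f(\xi_i)-\xi_i\cdot v\big)-\mathcal E-C\delta N .
\end{equation}

The right side is affine in $v$, so (\ref{tilt}) extends from the vertices to the convex hull of $S$. Let $v_0$ be a subgradient of $f$ at $0$. By Lemma \ref{lemf}(ii),
$$
f(0)+g\cdot v_0\le f(g)\le C+\max_{u\in S}g\cdot u\qquad\text{for all }g\in\R^d,
$$
so $v_0$ lies in that convex hull. Since $f(\xi_i)-\xi_i\cdot v_0\ge f(0)$, the choice $v=v_0$ gives (\ref{goal}) again.

In both cases, take the infimum over $p$ in (\ref{goal}), take expectations, and let $N\to\infty$ and then $\delta\to0$.
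\end{proof}

By (\ref{small1}) and Lemma \ref{lemlow}, on letting $\eta\to0$, the lower limit of $N^{-1}E\log|\det M|$ is at least $F(z)$. By Lemma \ref{lemf}(i) and the inequality $\log|\det M|\le\LL_\eta(M,p)$, the upper limit is at most $f_\eta(g)$ for all $\eta,g$ in the open case, and at most $f_\eta(0)$ for all $\eta$ in the periodic case. Thus
\begin{equation}\label{mean}
\frac1NE\log|\det M|\longrightarrow F(z).
\end{equation}
Along our sequences $\sum N^{-2}<\infty$. So (\ref{small2}) and the Borel--Cantelli lemma give
\begin{equation}\label{as}
\frac1N\log|\det M|\stackrel{a.s.}\longrightarrow F(z).
\end{equation}

We conclude as in \cite{PZ}. By Fubini's theorem, with probability one (\ref{as}) holds for almost every $z$. The empirical spectral distributions are supported in a fixed disk. The Lower Envelope Theorem \cite[Theorem I.6.9]{ST} states that if such measures $\mu_k$ converge weakly to $\mu$, then
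$$
\limsup_k\int\log|z-w|\,d\mu_k(w)=\int\log|z-w|\,d\mu(w)
$$
outside a set of capacity zero. Hence every subsequential limit $\mu$ satisfies $\int\log|z-w|\,d\mu(w)=F(z)$ almost everywhere, and so $\mu=(2\pi)^{-1}\Delta F$. \qed

\subsection{Proof of Corollary \ref{cor}}

Theorem \ref{main}(a), applied to $H_g$, shows that $\mu_g$ exists and that $\int\log|z-w|\,d\mu_g(w)=f(z,g)$ almost everywhere. The transpose of $(H_g)_\Lambda$ is $(H_{-g})_\Lambda$. By Lemma \ref{lemf}, $f(z,\cdot)$ is therefore even and convex, with its minimum at $0$. It follows that
$$
G:=\{g:\mu_g=\mu_0\}=\{g:f(z,g)\le f(z,0)\text{ for almost every }z\}
$$
is closed, convex and symmetric. It is bounded, because $f(z,g)\ge\|g\|_\infty$ by Lemma \ref{lemf}(ii).

Taking traces of powers gives $\int w^k\,d\mu_g(w)=EH_g^k(0,0)$, which does not depend on $g$. If $\mu_g$ is carried by $\R$, these moments determine it, and so $g\in G$.

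For the last assertion we use the theorem of Aizenman and Molchanov \cite{AM}. If the supremum of the density is small enough, there are $C,m>0$ such that
$$
E|(H_\Lambda-z)^{-1}(x,y)|^{1/2}\le Ce^{-m|x-y|}
$$
for all cubes $\Lambda$, all $x,y\in\Lambda$ and all $z\notin\R$. Let $|g|<2m$ and $\Lambda=\{1,\dots,L\}^d$, and write $(H_g)_L^{\per}=(H_g)_\Lambda+\Gamma$. The matrix $\Gamma$ has $O(L^{d-1})$ nonzero columns, each with at most $2d$ nonzero entries, and these are bounded. The entries of $R=((H_g)_\Lambda-z)^{-1}$ are $e^{g\cdot(y-x)}(H_\Lambda-z)^{-1}(x,y)$, so $E\|R\Gamma\delta_y\|_2^{1/2}\le C$. By Hadamard's inequality,
$$
E\log|\det(1+R\Gamma)|\le\sum_yE\log(1+\|R\Gamma\delta_y\|_2)\le CL^{d-1}.
$$
Since $\det((H_g)_L^{\per}-z)=\det(H_\Lambda-z)\det(1+R\Gamma)$, the two cases of (\ref{mean}) give $f(z,g)\le f(z,0)$ for $z\notin\R$. Thus $g\in G$. \qed

\subsection{Proof of Theorem \ref{weak}}

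Write $\Lambda=\Lambda_L$, $\lambda=\lambda_L$, $B=A_\Lambda-z$, $M=B+\lambda V_\Lambda$ and $F_0=\min_g\mathcal R(z,g)$. Inequality (\ref{small2}), applied to $M/\lambda$, holds uniformly in $\lambda$. By the end of the proof of Theorem \ref{main}, it suffices to show that $N^{-1}E\log|\det M|\to F_0$.

For every $p$, the singular values of $M_p$ and $B_p$ differ by at most $K\lambda$. Lemma \ref{lemf}(i) with $V=0$ therefore bounds the upper limit by $F_0$.

For the lower limit we first prove that
\begin{equation}\label{clean}
\inf_p\LL_\eta(B,p)\ge NF_0-o(N),\qquad\eta=\lambda^2 .
\end{equation}
Lemma \ref{lemlow} does not apply, since $\eta$ now depends on $L$. We use the translation invariance of $A$ instead. Put $w=\log(1/\eta)$. By Lemma \ref{lemgrad} we may assume $\|\nabla p\|_{\Lambda^\circ}\le CNw$. Since $w\to\infty$ and $w^3=o(L)$, the integers $s=\lceil L^{1/3}\rceil$ and $b=s^2$ satisfy
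\begin{equation}\label{scales}
w/s\to0,\qquad sw/b\to0,\qquad bw/L\to0 .
\end{equation}
Let $Q=\{1,\dots,s\}^d$, and set
$$
\varphi(y)=\min\big\{1,\ b^{-1}\big(\dist(y,\Z^d\setminus\Lambda)-2s\big)^+\big\},\qquad\Phi=\sum_y\varphi(y).
$$
As the boundary of $\mathcal D$ is Lipschitz, $\Phi=N(1-O(b/L))$. For a function $q$ on $Q^r$ let $J(q)=\log\vol_q(Q)$, computed for $A-z$. By the Cauchy--Binet formula, $J$ is convex.

Choose a uniformly random translate of the lattice $(s+2r)\Z^d$ and an independent uniform $U\in(0,1)$. Let $\Omega$ be the union of the cubes $y+Q$ over the points $y$ of the translate with $\varphi(y)>U$. These cubes are more than $2r$ apart. The mean of $|\Lambda\setminus\Omega|$ is $O(N/s+Nb/L)$, which is $o(N/w)$. Averaging (\ref{sel}) and using Jensen's inequality, we get
\begin{equation}\label{jensen}
\begin{split}
\LL_\eta(B,p)&\ge(s+2r)^{-d}\sum_y\varphi(y)J\big(p(y+\cdot)\big)-o(N)\\
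&\ge(s+2r)^{-d}\,\Phi\,J(\bar p)-o(N),
\end{split}
\end{equation}
where $\bar p(x)=\Phi^{-1}\sum_y\varphi(y)p(x+y)$.

The function $\varphi$ is $b^{-1}$-Lipschitz. Summation by parts shows that all second differences of $\bar p$ on $Q^r$ are bounded by $C\|\nabla p\|_{\Lambda^\circ}/(b\Phi)\le Cw/b$. Hence on $Q^r$ the function $\bar p$ is within $Cs^2w/b=o(s)$ of an affine function, with slope $\xi$ say. For $V=0$, Lemma \ref{lemf}(iii) says that $\log d_y(\xi)=\mathcal R(z,\xi)\ge F_0$. So Lemma \ref{lemf}(iv) gives $J(\bar p)\ge s^d(F_0-o(1))$, uniformly in $p$. With (\ref{jensen}), this proves (\ref{clean}).

By (\ref{clean}) and Lemma \ref{lemstable} with $t=\lambda$,
\begin{equation}\label{Zclean}
Z_\lambda(B)^{1/2}\ge e^{NF_0-o(N)}.
\end{equation}
It remains to pass from $B$ to $M$. Expanding in the diagonal entries gives
$$
D_T(B)=\sum_{T'\supset T}D_{T'}(M)\prod_{x\in T'\setminus T}(-\lambda V_x),
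$$
and therefore
$$
Z_\lambda(B)^{1/2}\le\sum_T\lambda^{|T|}|D_T(B)|\le\sum_T\big((1+K)\lambda\big)^{|T|}|D_T(M)| .
$$
Fix $\kappa,t\in(0,1/2)$. Since $|D_T(M)|\le C^N$ and $\lambda\to0$, the terms of the last sum with $|T|>\kappa N$ contribute at most $e^{N(F_0-1)}$ for large $L$. There are at most $e^{N\sigma(\kappa)}$ other terms, where $\sigma(\kappa)=-\kappa\log\kappa-(1-\kappa)\log(1-\kappa)$. Each of them is at most $((1+K)/t)^{\kappa N}Z_{t\lambda}(M)^{1/2}$. By (\ref{Zclean}), for every value of the potential,
$$
\frac1{2N}\log Z_{t\lambda}(M)\ge F_0-\sigma(\kappa)-\kappa\log\frac{1+K}t-o(1),
$$
with a deterministic $o(1)$. Apply Lemma \ref{lemball} to $M/\lambda$, noting that $Z_t(M/\lambda)=\lambda^{-2N}Z_{t\lambda}(M)$. This gives
$$
\liminf_{L\to\infty}\frac1NE\log|\det M|\ge F_0-\sigma(\kappa)-\kappa\log\frac{1+K}t-\omega(t).
$$
Letting $\kappa\to0$ and then $t\to0$ completes the proof. \qed

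\end{document}
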